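\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage{cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title[$C^r$ almost isometric embeddings]
{$C^r$ almost isometric embeddings below the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
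We study which Riemannian metrics are $C^r$ limits of metrics induced by smooth embeddings into $\R^q$. For $n$-dimensional balls, spheres and tori and every $r\geq2$ we show by convex integration that all metrics are such limits once $q\geq\frac{n(n+1)}{2}-\frac{n^2}{(\sqrt r+3)^2}+C_rn$. For $q\leq\frac{n(n+1)}{2}-\frac{n^2}{r+1}$ the induced metrics are nowhere dense. The optimal saving on the Janet dimension is therefore asymptotic to $n^2/r$ as first $n$ and then $r$ tend to infinity.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the border between flexibility and rigidity for the system
\begin{equation}\label{e:iso}
\nabla u^T\nabla u=g,
\end{equation}
where $g$ is a smooth metric on a compact $n$-dimensional manifold $\cM$ and $u:\cM\to\R^q$. There are $n_*=\frac12n(n+1)$ equations, so the system is overdetermined when $q$ is smaller than the Janet dimension $n_*$. We ask how accurately it can still be solved. More precisely, let $q_r(\cM)$ be the least $q$ such that every smooth metric on $\cM$ is a $C^r$ limit of metrics induced by smooth embeddings into $\R^q$. The problem is to determine $q_r(\cM)$.

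In high regularity the number $n_*$ governs the theory. Janet and Cartan \cite{Jan26,Car27} solved \eqref{e:iso} locally for analytic $g$ and $q=n_*$. Nash \cite{Nash56} found global smooth solutions for large $q$, and Gromov and G\"unther \cite{Gro86,Gun89} lowered the dimension to $n_*+O(n)$. For $q<n_*$ a count of jets shows that a generic metric has no smooth isometric immersion, even locally \cite{GR70}. The first obstruction comes from the Gauss equations, see \cite{BBG83}, but when $q$ is close to $n_*$ the count needs derivatives of high order. This leaves room for flexibility at any fixed order. Gromov asks in \cite[Section 3]{Gr22} for which $i\geq2$ all smooth metrics have $C^i$ isometric immersions into $\R^{n_*-1}$, see also \cite{Gr17}.

In low regularity $n_*$ is no barrier. The theorem of Nash and Kuiper \cite{Nash54,Kui55} gives $C^1$ solutions near every strictly short immersion of positive codimension, so that $q_0(\cM)$ is simply the embedding dimension of a closed manifold $\cM$. In codimension one, local $C^{1,\alpha}$ solutions were obtained for $\alpha<\frac{1}{n^2+n+1}$ in \cite{CDS12}, and Cao and Sz\'ekelyhidi \cite{CS19} reached the same exponent with data prescribed on a hypersurface. For the problem without prescribed data the exponent has since been raised to $\frac{1}{n^2-n+1}$ in \cite{CHI25} and to $\frac{1}{2n-1}$ in \cite{In26}. Arbitrary codimension is treated in \cite{LL26}. Every $\alpha<1$ is possible for large $q$ by \cite{Kal78}, and locally for $q=n_*+1$ by \cite{CHIL26}. By the commutator estimate of \cite{CDS12}, mollifying a $C^{1,\alpha}$ solution yields induced metrics which converge in $C^s$ for $s<2\alpha$. Thus all these results stop short of $C^2$, where curvature begins to matter. We have not found in the literature any bound $q_r(\cM)<n_*$ with $r\geq2$.

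Our purpose is to carry convex integration beyond this point. For every finite $r$ and large $n$ we save a fixed proportion of the Janet dimension, and this proportion is asymptotically the best possible as $r\to\infty$.

\subsection{Main results and ideas.}
The construction takes place on the torus $\T^n=\R^n/\Z^n$. We write $\Sym_n$ for the symmetric $n\times n$ matrices and call $u$ strictly short if $g-\nabla u^T\nabla u$ is positive definite. The linearization of \eqref{e:iso} has the form $2\sym\nabla w+A=h$, where $A$ takes values in the span of the second fundamental forms of $u$. We single out the following candidates for this span.

\begin{definition}\label{d:adapted}
A subspace $\cA\subset\Sym_n$ is \emph{adapted of order $r$ with block size $b$} if $\{1,\dots,n\}$ can be partitioned into blocks of at most $b$ elements so that
\begin{itemize}
\item[(i)] $\cA$ is spanned by matrices each of which is supported in $(B\times B')\cup(B'\times B)$ for some blocks $B,B'$, possibly equal;
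\item[(ii)] $\cA$ has a basis $\xi_1\otimes\xi_1,\dots,\xi_k\otimes\xi_k$, where each $\xi_\alpha\in\R^n$ has at most $2b$ nonzero entries;
\item[(iii)] every polynomial map $h:\R^n\to\Sym_n$ of degree at most $r$ equals $2\sym\nabla w+A$, with polynomial maps $w:\R^n\to\R^n$ and $A:\R^n\to\cA$ of degrees at most $r+1$ and $r$.
\end{itemize}
\end{definition}

The first theorem reduces the approximation problem to this algebraic notion, at the price of a number of dimensions which is only linear in $n$.

\begin{theorem}{\bf [Almost isometric approximation]}\label{t:approx}
Let $n,r\geq2$, and suppose that $\Sym_n$ contains an adapted subspace of order $r$, block size $b$ and dimension $k\geq\frac34n_*$. Let $q_0\geq k+2n$ and $q\geq q_0+C(r,b)n$, where $C(r,b)$ is a suitable constant. Then for every smooth metric $g$ on $\T^n$, every smooth strictly short map $\bar u:\T^n\to\R^{q_0}\subset\R^q$ and every $\eps>0$ there is a smooth embedding $u:\T^n\to\R^q$ with
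$$
\|u-\bar u\|_{C^0}+\|\nabla u^T\nabla u-g\|_{C^r}<\eps.
$$
\end{theorem}

Here is the idea. By (iii) the linearized equation can be solved to order $r$ on each cell of a fine grid. Gluing these solutions leaves an error on thin walls between the cells. At a vertex of the grid this error has all $n_*$ components, so nothing is gained yet. Instead we give \emph{each Taylor coefficient its own grid}. The grids are shifted so that at most $n$ walls pass through any point, and by (i) the error on a single wall has a bounded number of components. Such an error can be absorbed, to any accuracy in $C^\infty$, by $O(n)$ Nash spirals placed in separate coordinates (see Sections \ref{s:preliminary} and \ref{s:iteration}).

It remains to find adapted subspaces of small dimension. This is the content of the second theorem.

\begin{theorem}{\bf [Adapted subspaces]}\label{t:subspace}
Let $r\geq2$ and $T=\lceil\sqrt r\,\rceil+2$. There is $b=b(r)$ such that, for every $n$, $\Sym_n$ contains an adapted subspace $\cA$ of order $r$ and block size $b$ with
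$$
n_*-\frac{n^2}{T^2}\leq\dim\cA\leq n_*-\frac{n^2}{T^2}+bn.
$$
\end{theorem}

Together with the classical count of jets, the two theorems give our main result.

\begin{theorem}{\bf [Density of induced metrics]}\label{t:main}
For every $r\geq2$ there is a constant $C_r$ with the following property. Let $n\geq 2$ and let $\cM$ be a compact $n$-dimensional manifold, possibly with boundary, which embeds in $\T^{n+1}$, for instance a ball, a sphere or a torus. Then
$$
n_*-\frac{n^2}{r+1}<q_r(\cM)\leq n_*-\frac{n^2}{(\lceil\sqrt r\,\rceil+2)^2}+C_rn.
$$
Moreover, for $q\leq n_*-\frac{n^2}{r+1}$ the induced metrics are nowhere dense in the $C^r$ topology.
\end{theorem}

This can be read as a regularity threshold. Fix a small $\kappa>0$ and let $q=\lfloor n_*-\kappa n^2\rfloor$ with $n$ large. Then induced metrics are dense in $C^r$ if $(\sqrt r+3)^2<1/\kappa$, and nowhere dense if $r+1\geq1/\kappa$. The transition from flexibility to rigidity thus occurs at $r=(1+O(\sqrt\kappa))/\kappa$. Below it there is no obstruction, local or global, which is closed in $C^r$. For example, every metric on the sphere can be approximated together with its curvature tensor in dimension $\frac7{16}n^2+O(n)$.

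Several ingredients are borrowed. The spirals, and the use of the second fundamental form to correct the metric linearly, are Nash's \cite{Nash54,Nash56}. The lower bound is the argument of \cite{GR70}. Concentrating a defect on a thin skeleton is familiar from Regge calculus \cite{Reg61} and is in the spirit of holonomic approximation \cite{EM02}. Prescribing different derivatives of a polynomial at different points is Abel--Gontcharoff interpolation \cite{Dav63}. In Section \ref{s:subspace} we use a dimension count from the theory of quiver representations \cite{Sch92} and a trace inequality from operator scaling \cite{Gur04}.

We stress that our embeddings are not exactly isometric. Theorem \ref{t:main} answers the approximate form of Gromov's question for large $n$, not the question itself, and it says nothing about the optimal H\"older exponent in codimension one. We do not know whether it holds for all closed manifolds, nor the best coefficient of $n^2$ for every fixed $r$.

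\section{Preliminaries}\label{s:preliminary}
We fix notation and prove three elementary lemmas. All functions are smooth, and they are defined on $\T^n$ unless stated otherwise. We write $\|\cdot\|_j$ for the $C^j$ norm, $|\cdot|$ for the operator norm of a matrix, and $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$.

The objects in our construction depend on a large parameter $\Lambda$. For $E>0$ and $\lambda\geq1$, the notation
$$
f=O(E;\lambda)\quad\text{means}\quad\|f\|_j\leq C_jE\lambda^j\ \text{ for all }j\geq0,
$$
with constants $C_j$ independent of $\Lambda$. Such a bound remains true if $\lambda$ is increased. If $f=O(E;\lambda)$ and $f'=O(E';\lambda)$, then $ff'=O(EE';\lambda)$ and $\nabla f=O(E\lambda;\lambda)$.

For a finite index set we fix pairwise disjoint closed intervals $J_\alpha\subset(0,1)$ and smooth $1$-periodic functions $s_\alpha$ with $s_\alpha'=1$ outside $J_\alpha+\Z$. For an integer $\nu\geq1$ we then define the sawtooth maps
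\begin{equation}\label{e:saw}
t^\nu_\alpha(x)=\nu^{-1}\bigl(s_\alpha(\nu x_1),\dots,s_\alpha(\nu x_n)\bigr)=O(\nu^{-1};\nu).
\end{equation}
Note that $\partial_lt_\alpha^\nu(x)=e_l$ unless $\nu x_l\in J_\alpha+\Z$.

Next we recall Nash's spiral. For a function $\rho$, a vector $\zeta\in\Z^n$ and an integer $\nu\geq 1$, the map
\begin{equation}\label{e:spiral}
\psi=\frac{\rho}{2\pi\nu}\bigl(\cos(2\pi\nu\,\zeta\cdot x),\sin(2\pi\nu\,\zeta\cdot x)\bigr)
\end{equation}
satisfies
\begin{equation}\label{e:spiralmetric}
\nabla\psi^T\nabla\psi=\rho^2\zeta\otimes\zeta+(2\pi\nu)^{-2}\nabla\rho\otimes\nabla\rho.
\end{equation}
The last term does not oscillate, so it tends to zero in $C^\infty$ as $\nu\to\infty$.

\begin{definition}\label{d:wall}
A \emph{wall tensor of width $d$ and height $\omega>0$} is a finite sum
$$
c=\sum_\alpha\sum_{l=1}^n\sum_{i\in I_\alpha}f_{\alpha li}\,e_l\odot e_i,
$$
where each $I_\alpha\subset\{1,\dots,n\}$ has at most $d$ elements, $\|f_{\alpha li}\|_0\leq\omega$, and there are pairwise disjoint closed sets $Z_\alpha\subset\T^1$ such that $f_{\alpha li}(x)=0$ whenever $x_l\notin Z_\alpha$.
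\end{definition}

\begin{lemma}\label{l:wall}
Let $c$ be a wall tensor of width $d$ and height $\omega$, and let $\tau>4nd\omega$. For any $r$ and $\eps>0$ there is $\psi:\T^n\to\R^{2n(2d+1)}$ with
$$
\|\psi\|_0+\|\nabla\psi^T\nabla\psi-(\tau\Id+c)\|_r<\eps.
$$
\end{lemma}

\begin{proof}
Choose $\chi_\alpha:\T^1\to[0,1]$ with pairwise disjoint supports and $\chi_\alpha=1$ on $Z_\alpha$. The functions $\rho^\pm_{\alpha li}=\chi_\alpha(x_l)(\omega\pm\frac14f_{\alpha li})^{1/2}$ are smooth, and
$$
\sum_\pm(\rho^\pm_{\alpha li})^2(e_l\pm e_i)\otimes(e_l\pm e_i)
=f_{\alpha li}\,e_l\odot e_i+2\omega\chi_\alpha^2(x_l)(e_l\otimes e_l+e_i\otimes e_i).
$$
At any point, $\chi_\alpha(x_l)\neq0$ for at most $n$ pairs $(\alpha,l)$. The last terms therefore add up to a nonnegative diagonal matrix of trace at most $4nd\omega<\tau$. Hence
$$
\tau\Id+c=\sum_{\alpha,l,i,\pm}(\rho^\pm_{\alpha li})^2(e_l\pm e_i)\otimes(e_l\pm e_i)+\sum_{i=1}^n\rho_i^2\,e_i\otimes e_i
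$$
with smooth positive $\rho_i$. Attach a spiral \eqref{e:spiral} to every term. Fix $l$, a sign and $j\leq d$, and let $i$ be the $j$-th element of $I_\alpha$, if there is one. As $\alpha$ varies, the corresponding spirals have disjoint supports, so we may add them in a single copy of $\R^2$. In this way $2nd+n$ planes suffice, and the claim follows from \eqref{e:spiralmetric} with $\nu$ large.
\end{proof}

We shall perturb maps near a fixed embedding $\underline u:\T^n\to\R^{q_0}$ which satisfies $\nabla\underline u^T\nabla\underline u\geq\tau\Id$ for some $\tau>0$. Assume $q_0\geq k+2n$. The normal bundle then has rank at least $k+n$, so it has $k$ orthonormal sections. Let $\underline\cN(x)$ be the matrix with these columns. We call $u:\T^n\to\R^{q_0}$ \emph{admissible} if
$$
|\nabla u-\nabla\underline u|\leq\tfrac12\sqrt\tau\quad\text{ on }\T^n.
$$
In this case the columns of $(\nabla u,\underline\cN)$ are independent. Indeed, $\nabla u\,y+\underline\cN y'=0$ implies
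$$
\sqrt\tau|y|\leq|\nabla\underline u\,y+\underline\cN y'|=|(\nabla u-\nabla\underline u)y|\leq\tfrac12\sqrt\tau|y|.
$$
The Gram--Schmidt process therefore yields a $q_0\times k$ matrix $\cN_u$ whose columns are orthonormal and normal to $u$. Put $\cT_u=\nabla u(\nabla u^T\nabla u)^{-1}$.

\begin{lemma}\label{l:perturb}
Let $u$ be admissible, let $w:\T^n\to\R^n$, $\phi:\T^n\to\R^k$, and set $z=\cT_uw+\cN_u\phi$, $u'=u+z$. Then
\begin{equation}\label{e:perturb}
\nabla u'^T\nabla u'=\nabla u^T\nabla u+2\sym\nabla w-2z\cdot\nabla^2u+\nabla z^T\nabla z.
\end{equation}
If $\nabla u=O(1;\lambda)$, then $\cT_u,\cN_u=O(1;\lambda)$. If in addition $u'$ is admissible and $\nabla z=O(E;\lambda)$ with $E\leq1$, then $\cN_{u'}=\cN_u+O(E;\lambda)$.
\end{lemma}

\begin{proof}
Differentiating $\partial_iu\cdot z=w_i$ gives \eqref{e:perturb}. The matrices $\cT_u$ and $\cN_u$ are fixed smooth functions of $(x,\nabla u)$ on a compact set which is convex in the second variable. The estimates follow from the chain rule and the mean value formula.
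\end{proof}

The last lemma is the count of jets.

\begin{lemma}\label{l:count}
Let $q\leq n_*-\frac{n^2}{r+1}$. On any compact $n$-dimensional manifold, the metrics induced by smooth maps into $\R^q$ are nowhere dense in the $C^r$ topology.
\end{lemma}

\begin{proof}
Fix coordinates near a point $x_0$ and let $m=\binom{n+r}{r}$. The $r$-jet of $\nabla u^T\nabla u$ at $x_0$ has $n_*m$ components. They are polynomials in the vectors $\partial^\gamma u(x_0)$ with $1\leq|\gamma|\leq r$ and the numbers $\partial^\gamma u(x_0)\cdot\partial_iu(x_0)$ with $|\gamma|=r+1$. The number of these variables is
$$
q(m-1)+n\binom{n+r}{r+1}<\Bigl(q+\frac{n^2}{r+1}\Bigr)m\leq n_*m.
$$
So some nonzero polynomial vanishes on the $r$-jets at $x_0$ of all induced metrics. The metrics whose jet annihilates this polynomial form a $C^r$-closed set with empty interior.
\end{proof}

\section{Main Iteration Propositions}\label{s:iteration}
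Throughout this section $\cA$ is adapted of order $r$ with block size $b$, the vectors $\xi_1,\dots,\xi_k$ are those of Definition \ref{d:adapted}, and $d=(r+2)b$. The first proposition is the core of the paper. It solves the overdetermined linearized equation to high accuracy, up to one wall tensor.

\begin{proposition}\label{p:linear}{\bf[Linear step]}
Let $h:\T^n\to\Sym_n$ satisfy $h=O(E;\lambda)$, and let $\nu\geq\lambda$ be an integer. There are $w:\T^n\to\R^n$, $A:\T^n\to\cA$ and a wall tensor $c$ of width $d$ and height $CE$ such that
\begin{gather}
w=O(E/\nu;\nu),\qquad A=O(E;\nu),\label{e:lin-1}\\
2\sym\nabla w+A=h+c+O\bigl(E(\lambda/\nu)^{r+1};\nu\bigr).\label{e:lin-2}
\end{gather}
\end{proposition}

\begin{proof}
\emph{A graded basis.} Let $\mathcal S$ be the space of polynomial pairs $S=(w,A)$ as in Definition \ref{d:adapted}(iii), and let $\cL S=2\sym\nabla w+A$. The \emph{multidegree} of $x^\gamma e_i$, or of $x^\gamma e_i\odot e_j$, records how many of its indices lie in each block. Here $i$ and $j$ are counted along with the indices in $x^\gamma$. By Definition \ref{d:adapted}(i) this makes $\mathcal S$ a graded space, and $\cL$ preserves the multidegree.

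For $i\leq j$ let $F_{ij}$ be the symmetric matrix with entries $1$ at $(i,j)$ and $(j,i)$ and $0$ elsewhere. By Definition \ref{d:adapted}(iii), for each $\alpha=(\gamma,i,j)$ with $|\gamma|\leq r$ there is a homogeneous $S_\alpha\in\mathcal S$ with $\cL S_\alpha=\frac{x^\gamma}{\gamma!}F_{ij}$. We call these indices \emph{principal}. Adding a homogeneous basis of $\ker\cL$, we obtain a basis $\{S_\alpha=(w_\alpha,A_\alpha)\}$ of $\mathcal S$.

Let $m_\alpha\leq r+2$ be the sum of the entries of the multidegree of $S_\alpha$. Then $w_\alpha$ and $A_\alpha$ are homogeneous polynomials of degrees $m_\alpha-1$ and $m_\alpha-2$. Write $\alpha\prec\beta$ if the multidegree of $S_\alpha$ is entrywise at most that of $S_\beta$ and differs from it. Let $I_\alpha$ be the union of the blocks occurring in the multidegree of $S_\alpha$. It has at most $d$ elements, and
\begin{equation}\label{e:support}
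w_\beta\text{ takes values in }\operatorname{span}\{e_i:i\in I_\alpha\}\quad\text{if }\beta=\alpha\text{ or }\beta\prec\alpha.
\end{equation}

The space $\mathcal S$ is translation invariant, so we may write
$$
S_\beta(y+\cdot)=\sum_\alpha M_{\alpha\beta}(y)S_\alpha.
$$
By Taylor's formula, $M_{\alpha\beta}$ is a homogeneous polynomial of degree $m_\beta-m_\alpha$ if $\alpha\prec\beta$, and $M_{\alpha\beta}=\delta_{\alpha\beta}$ otherwise. For principal $\alpha=(\gamma,i,j)$, the $\alpha$-th coordinate of $S(y+\cdot)$ is $\partial^\gamma(\cL S)_{ij}(y)$. In particular $M_{\alpha\beta}=0$ if $\alpha$ is principal and $\beta$ is not.

\smallskip
\emph{Interpolation.} Put $h_\alpha=\partial^\gamma h_{ij}$ for principal $\alpha$, and $h_\alpha=0$ for the other indices. Let $Y=(y_\alpha)$ be a family of points of $\R^n$, one for each index. We look for $S^Y=(w^Y,A^Y)\in\mathcal S$ such that
\begin{equation}\label{e:interp}
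\text{the $\alpha$-th coordinate of $S^Y(y_\alpha+\cdot)$ equals $h_\alpha(y_\alpha)$, for all $\alpha$.}
\end{equation}
The matrix $(M_{\alpha\beta}(y_\alpha))$ of this linear system is unitriangular with respect to $\prec$, and hence so is its inverse. Thus $S^Y$ exists, is unique, and depends smoothly on $Y$.

The point $y_\alpha$ enters only the $\alpha$-th equation. Consequently the derivative of $S^Y$ with respect to a coordinate $y_{\alpha,l}$ satisfies the homogeneous form of all the other equations. It is therefore a combination of $S_\alpha$ and the $S_\beta$ with $\beta\prec\alpha$. By \eqref{e:support},
\begin{equation}\label{e:sparse}
\frac{\partial w^Y}{\partial y_{\alpha,l}}\ \text{ takes values in }\operatorname{span}\{e_i:i\in I_\alpha\}.
\end{equation}

Now let $t_\alpha=t_\alpha^\nu$ be the sawtooth maps \eqref{e:saw} for our index set, and define
$$
Y(x)=\bigl(x-t_\alpha(x)\bigr)_\alpha,\qquad(w,A)(x)=S^{Y(x)}(x).
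$$

\smallskip
\emph{Estimates.} Expand $S^{Y(x)}(x+\cdot)=\sum_\beta p_\beta(x)S_\beta$. Then \eqref{e:interp} reads
\begin{equation}\label{e:coeff}
p_\alpha+\sum_{\beta\succ\alpha}M_{\alpha\beta}(-t_\alpha)\,p_\beta=h_\alpha(x-t_\alpha).
\end{equation}
In particular the $p_\beta$ are periodic. The right hand side is $O(E\nu^{m_\alpha-2};\nu)$, since $m_\alpha=|\gamma|+2$ for principal $\alpha$ and $\lambda\leq\nu$. Moreover $M_{\alpha\beta}(-t_\alpha)=O(\nu^{m_\alpha-m_\beta};\nu)$. Downward induction on $m_\alpha$ gives
\begin{equation}\label{e:p}
p_\alpha=O(E\nu^{m_\alpha-2};\nu).
\end{equation}
As $w=\sum_{m_\beta=1}p_\beta w_\beta(0)$ and $A=\sum_{m_\beta=2}p_\beta A_\beta(0)$, this proves \eqref{e:lin-1}.

Let $\alpha$ be principal. Then $\sum_\beta M_{\alpha\beta}(-t_\alpha)h_\beta(x)$ is the Taylor polynomial of $h_\alpha$ at $x$ of degree $r-|\gamma|$, evaluated at $x-t_\alpha$. We subtract it from \eqref{e:coeff} and use the integral form of the remainder to get
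$$
p_\alpha-h_\alpha+\sum_{\beta\succ\alpha}M_{\alpha\beta}(-t_\alpha)(p_\beta-h_\beta)=O\bigl(E\lambda^{r+1}\nu^{|\gamma|-r-1};\nu\bigr).
$$
Only principal $\beta$ occur in the sum, so the same induction yields $p_\alpha-h_\alpha=O(E(\lambda/\nu)^{r+1}\nu^{|\gamma|};\nu)$. The case $\gamma=0$ says that
\begin{equation}\label{e:frozen}
(\cL S^Y)(x)\big|_{Y=Y(x)}=h(x)+O\bigl(E(\lambda/\nu)^{r+1};\nu\bigr).
\end{equation}

\smallskip
\emph{The wall tensor.} By the chain rule,
$$
\partial_lw(x)-(\partial_lw^Y)(x)\big|_{Y=Y(x)}=\sum_\alpha f_{\alpha l}(x),
$$
where
$$
f_{\alpha l}(x)=\bigl(1-s_\alpha'(\nu x_l)\bigr)\frac{\partial w^Y}{\partial y_{\alpha,l}}(x)\Big|_{Y=Y(x)}.
$$
The left hand side equals $\partial_lw-\sum_{m_\beta=2}p_\beta\,\partial_lw_\beta(0)$. It is periodic, and bounded by $CE$ in view of \eqref{e:lin-1} and \eqref{e:p}. The field $f_{\alpha l}$ vanishes unless $\nu x_l\in J_\alpha+\Z$, and for fixed $l$ these conditions exclude each other. So each $f_{\alpha l}$ is itself periodic and bounded by $CE$. By \eqref{e:sparse},
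$$
c=2\sum_{\alpha,l}e_l\odot f_{\alpha l}
$$
is a wall tensor of width $d$ and height $CE$. Finally, $2\sym\nabla w+A-c$ is the left hand side of \eqref{e:frozen}, which gives \eqref{e:lin-2}.
\end{proof}

To use Proposition \ref{p:linear} we need a map whose second fundamental forms span $\cA$ away from some walls, up to a small error. Let $0<\sigma\leq1$, let $\mu\geq\sigma^{-4}$ be an integer, and set $K=\sigma\mu$. With the sawtooth maps for the index set $\{1,\dots,k\}$, define $v:\T^n\to\R^k$ by
$$
v_\alpha=\tfrac12K\theta_\alpha^2,\qquad\theta_\alpha=\xi_\alpha\cdot t^\mu_\alpha.
$$
Thus $v=O(\sigma/\mu;\mu)$. We have
\begin{equation}\label{e:theta}
\begin{split}
\nabla\theta_\alpha-\xi_\alpha&=\sum_l\xi_{\alpha,l}\bigl(s_\alpha'(\mu x_l)-1\bigr)e_l,\\
\nabla^2\theta_\alpha&=\mu\sum_l\xi_{\alpha,l}\,s_\alpha''(\mu x_l)\,e_l\otimes e_l,
\end{split}
\end{equation}
and only the at most $2b$ indices $l$ with $\xi_{\alpha,l}\neq0$ occur. For $\lambda\geq\mu$ we call an admissible map $u$ \emph{prepared at frequency $\lambda$} if
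\begin{equation}\label{e:prepared}
\nabla u=O(1;\lambda),\qquad\nabla^2u=\cN_u\nabla^2v+O(\sigma K;\lambda).
\end{equation}

\begin{proposition}\label{p:prepare}{\bf[Preparation]}
Let $u$ be admissible with $\nabla u=O(1;\sigma^4\mu)$. There are $z=O(\sigma/\mu;\mu)$ and a wall tensor $c$ of width $d$ and height $C\sigma^2$ such that $u'=u+z$ satisfies
$$
\nabla u'^T\nabla u'=\nabla u^T\nabla u+c+O(\sigma^4;\mu).
$$
If $u'$ is admissible, then it is prepared at frequency $\mu$.
\end{proposition}

\begin{proof}
Let $w=-\frac16K^2\sum_\alpha\theta_\alpha^3\xi_\alpha=O(\sigma^2/\mu;\mu)$ and $z=\cT_uw+\cN_uv$. By \eqref{e:theta},
$$
c=2\sym\nabla w+\nabla v^T\nabla v=\sum_\alpha K^2\theta_\alpha^2\,(\nabla\theta_\alpha-\xi_\alpha)\odot\nabla\theta_\alpha
$$
is a wall tensor of width $2b\leq d$ and height $C\sigma^2$. Since $\cT_u,\cN_u=O(1;\sigma^4\mu)$, we have
$$
\nabla z=\cT_u\nabla w+\cN_u\nabla v+O(\sigma^5;\mu),\qquad z\cdot\nabla^2u=O(\sigma^5;\mu).
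$$
As $\cT_u^T\cN_u=0$, it follows that $\nabla z^T\nabla z=\nabla v^T\nabla v+O(\sigma^4;\mu)$. The first claim is now a consequence of \eqref{e:perturb}.

Differentiating once more, $\nabla^2u'=\cN_u\nabla^2v+O(\sigma^2\mu;\mu)$. Here $\sigma^2\mu=\sigma K$ and $\nabla^2v=O(K;\mu)$. By Lemma \ref{l:perturb}, $\cN_{u'}=\cN_u+O(\sigma;\mu)$. This gives \eqref{e:prepared} for $u'$.
\end{proof}

For a prepared map the linear step lifts to the nonlinear problem.

\begin{proposition}\label{p:stage}{\bf[Stage]}
Let $u$ be prepared at frequency $\lambda$ and let $h=O(E;\lambda)$ be a symmetric tensor. Let $\nu\geq\lambda$ be an integer with
\begin{equation}\label{e:stage-ass}
(\lambda/\nu)^{r+1}\leq\sigma,\qquad E\nu^2\leq\sigma K^2.
\end{equation}
There are $z=O(\sigma^2/\nu;\nu)$ and two wall tensors $c,c'$ of width $d$ and height $C\sigma^2$ such that $u'=u+z$ satisfies
\begin{equation}\label{e:stage}
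\nabla u'^T\nabla u'=\nabla u^T\nabla u+h+c+c'+O(\sigma E;\nu).
\end{equation}
If $u'$ is admissible, then it is prepared at frequency $\nu$.
\end{proposition}

\begin{proof}
Since $K\leq\sigma\nu$, the assumption \eqref{e:stage-ass} implies $E\leq\sigma^3$. Take $w,A,c$ from Proposition \ref{p:linear} and write $A=\sum_\alpha a_\alpha\xi_\alpha\otimes\xi_\alpha$, so that $a_\alpha=O(E;\nu)$. Set
$$
\phi_\alpha=-\frac{a_\alpha}{2K},\qquad z=\cT_uw+\cN_u\phi=O(E/K;\nu).
$$
By \eqref{e:stage-ass}, $(E\nu/K)^2\leq\sigma E\leq\sigma^4$ and $E\nu^2/K\leq\sigma K$. Hence
\begin{equation}\label{e:z}
z=O(\sigma^2/\nu;\nu),\quad\nabla z^T\nabla z=O(\sigma E;\nu),\quad\nabla^2z=O(\sigma K;\nu).
\end{equation}
From \eqref{e:prepared} and $\cN_u^Tz=\phi$ we obtain
$$
-2z\cdot\nabla^2u=\frac1K\sum_\alpha a_\alpha\nabla^2v_\alpha+O(\sigma E;\nu)=A+c'+O(\sigma E;\nu),
$$
where
$$
c'=\sum_\alpha a_\alpha\bigl[(\nabla\theta_\alpha-\xi_\alpha)\odot(\nabla\theta_\alpha+\xi_\alpha)+\theta_\alpha\nabla^2\theta_\alpha\bigr].
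$$
By \eqref{e:theta}, $c'$ is a wall tensor of width $2b$ and height $CE$. Inserting this identity, \eqref{e:lin-2} and \eqref{e:z} into \eqref{e:perturb} proves \eqref{e:stage}. The last claim follows from \eqref{e:z} and from $\cN_{u'}=\cN_u+O(\sigma^2;\nu)$.
\end{proof}

\section{Proof of Theorem \ref{t:subspace}}\label{s:subspace}
We take for $\cA$ the orthogonal complement of a family of quadratic forms whose differentials satisfy no linear relation with polynomial coefficients of degree at most $r$. Spaces of polynomials carry the Fischer inner product. The monomials are orthogonal, $\|x^\gamma\|^2=\gamma!$, and multiplication by $x_i$ is adjoint to $\partial_i$. There are three steps.

\bigskip
\emph{Step 1. A generic linear system.} Let $\mathcal P_m$ be the space of polynomials of degree at most $m$ in the variables $x_{p,t}$, where $1\leq p\leq r+1$ and $1\leq t\leq T$. We claim that there is $D=D(r)\geq r+1$ such that, for almost every family $X=(X^p_t)$ of real $D\times D$ matrices, the system
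\begin{equation}\label{e:system}
\sum_px_{p,t}\,X^p_tf_p=0,\qquad t=1,\dots,T-1,
\end{equation}
has no nonzero solution with $f_p\in(\mathcal P_r)^D$.

Let $H=(\mathcal P_r)^{r+1}$ and $H'=(\mathcal P_{r+1})^{T-1}$. For $t\leq T-1$, let $G_{p,t}:H\to H'$ multiply the $p$-th component by $x_{p,t}$ and place the result in the $t$-th component. Then \eqref{e:system} reads $\sum_{p,t}(G_{p,t}\otimes X_t^p)f=0$ with $f\in H\otimes\R^D$. We first show that
\begin{equation}\label{e:expand}
\dim\sum_{p,t}G_{p,t}U>\dim U\quad\text{ for every subspace }0\neq U\subset H.
\end{equation}

For a monomial, let $n_{p,t}$ be its degree in $x_{p,t}$ and let $n_t=\sum_pn_{p,t}$. Let $R:H'\to H'$ multiply each monomial in the $t$-th component by $\max(1,n_t)^{-1/2}$, and put $\tilde G_{p,t}=RG_{p,t}$. The operators $\sum\tilde G_{p,t}\tilde G_{p,t}^*$ and $\sum\tilde G_{p,t}^*\tilde G_{p,t}$ are both diagonal in the monomial basis. The first has eigenvalues $n_t/\max(1,n_t)\leq1$. On a monomial in the $p$-th component the second has eigenvalue
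$$
\sum_{t=1}^{T-1}\frac{1+n_{p,t}}{1+n_t}\geq\frac{(T-1)^2}{\sum_{t=1}^{T-1}(1+n_t)}\geq\frac{(T-1)^2}{T-1+r}>1.
$$
The last inequality is $(T-1)(T-2)>r$, which holds by the choice of $T$. If $\Pi$ is the orthogonal projection onto $U$, then
$$
\dim U<\tr\Bigl(\Pi\sum_{p,t}\tilde G_{p,t}^*\tilde G_{p,t}\Bigr)=\tr\sum_{p,t}\tilde G_{p,t}\Pi\tilde G_{p,t}^*\leq\dim\sum_{p,t}\tilde G_{p,t}U,
$$
because the operator under the second trace lies between $0$ and $\Id$ and has range $\sum\tilde G_{p,t}U$. As $R$ is invertible, this is \eqref{e:expand}.

Now let $f\in H\otimes\R^D$ have rank $m\geq1$. Write $f=\sum_{i=1}^m\varphi_i\otimes z_i$, where the $\varphi_i$ are a basis of a subspace $U$ and the $z_i$ are independent. The vectors $X^p_tz_i$ can be prescribed freely. So the linear map $X\mapsto\sum(G_{p,t}\otimes X^p_t)f$ has image $(\sum G_{p,t}U)\otimes\R^D$, and by \eqref{e:expand} its kernel has codimension at least $(m+1)D$. The tensors of rank $m$ form a semialgebraic set of dimension at most $m(\dim H+D)$. Hence the set of $X$ for which \eqref{e:system} has a solution of rank $m$ has codimension at least $D-m\dim H$. Since $m\leq\dim H$, the claim holds with $D=(\dim H)^2+1$.

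\bigskip
\emph{Step 2. The quadratic forms.} Let $b=DT$ and $\ell=\lfloor n/b\rfloor$. Divide the coordinates into $\ell$ blocks of size $b$ and a remaining block, possibly empty. Denote the coordinates in the $a$-th full block by $x_{p,t}$, where $p=(a,j)$, $1\leq j\leq D$ and $1\leq t\leq T$. We call $t$ the \emph{level} of the coordinate. By Step 1 we can choose invertible matrices $X^p_t$, for all these $p$, so that \eqref{e:system} has only the trivial solution for every set of $r+1$ indices $p$.

For each $a\leq\ell$, each $p$ belonging to a different full block, and $1\leq i\leq D$, define
$$
Q_{a,p,i}(x)=\sum_{t=1}^{T-1}\sum_{j=1}^D(X^p_t)_{ji}\,x_{(a,j),t+1}\,x_{p,t}.
$$
We claim that a relation
\begin{equation}\label{e:syzygy}
\sum_{a,p,i}f_{a,p,i}\,dQ_{a,p,i}=0
\end{equation}
with polynomials $f_{a,p,i}$ of degree at most $r$ must be trivial.

Suppose it is not. Expanding in the variables of the remaining block, we may assume that these do not occur. Give $x_{p,t}$ the weight $-t$ and $dx_{p,t}$ the weight $t$. The form $dQ_{a,p,i}$ consists of terms $x_{p,t}\,dx_{(a,j),t+1}$ of weight $1$ and terms $x_{(a,j),t+1}\,dx_{p,t}$ of weight $-1$. Let $m$ be the largest weight of a monomial in any $f_{a,p,i}$, and let $\hat f_{a,p}$ be the part of weight $m$ of the vector $(f_{a,p,i})_i$. The part of weight $m+1$ of \eqref{e:syzygy} gives, for every $a$,
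$$
\sum_px_{p,t}\,X^p_t\hat f_{a,p}=0,\qquad t=1,\dots,T-1.
$$
Split these equations according to the degrees in the groups of variables $\{x_{p,1},\dots,x_{p,T}\}$. Each piece has total degree at most $r+1$. It therefore involves at most $r+1$ indices $p$, both in the variables and as labels of the unknowns, and is an instance of \eqref{e:system}. So all $\hat f_{a,p}$ vanish, contrary to the choice of $m$.

\bigskip
\emph{Step 3. The adapted subspace.} Identify quadratic forms with symmetric matrices, and let $\cA$ be the orthogonal complement of all $Q_{a,p,i}$ in $\Sym_n$. By Step 2 these forms are independent, so $\dim\cA=n_*-\ell(\ell-1)D^2$. The stated bounds follow from
$$
(n/b)^2-3n/b\leq\ell(\ell-1)\leq(n/b)^2.
$$
Each $Q_{a,p,i}$ is bilinear in two blocks, which gives Definition \ref{d:adapted}(i).

To check (iii), let $F:\R^n\to\Sym_n$ be a polynomial map of degree at most $r$ which is orthogonal to all $2\sym\nabla w+A$. Orthogonality to all $A$ means that $F=\sum f_{a,p,i}Q_{a,p,i}$ as matrices, with coefficients of degree at most $r$. Orthogonality to all $\sym\nabla w$ means that $F(x)x=0$. This is \eqref{e:syzygy}, so $F=0$.

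It remains to check (ii). For $y\in\R^D$ write $y^{a,t}=\sum_jy_je_{(a,j),t}$. The matrices $Q_{a,p,i}$ belong to
$$
\mathcal B_{a,p}=\Bigl\{\sum_{t=1}^{T-1}y_t^{a,t+1}\odot e_{p,t}:\ y_1,\dots,y_{T-1}\in\R^D\Bigr\}.
$$
These spaces are mutually orthogonal. Each is spanned by products of two coordinate vectors from different blocks whose levels differ by one. Hence $\cA$ is spanned by the coordinate products $e_i\odot e_j$ which lie in no $\mathcal B_{a,p}$, together with the spaces $\cA\cap\mathcal B_{a,p}$.

The space $\cA\cap\mathcal B_{a,p}$ is given by the equation $\sum_t(X^p_t)^Ty_t=0$. Since the matrices are invertible, it is spanned by solutions in which only two consecutive vectors $y_t,y_{t+1}$ are nonzero. Such an element differs from
$$
(y_t^{a,t+1}+y_{t+1}^{a,t+2})\odot(e_{p,t}+e_{p,t+1})
$$
by a combination of coordinate products with level difference $0$ or $2$, and these lie in $\cA$. Thus $\cA$ is spanned by products $\eta\odot\eta'$ in which each factor is supported in a single block. For such a product, $\eta\otimes\eta$ and $\eta'\otimes\eta'$ lie in $\cA$ as well, and hence so do both matrices $(\eta\pm\eta')\otimes(\eta\pm\eta')$. Their difference is $4\,\eta\odot\eta'$. So $\cA$ is spanned by matrices $\xi\otimes\xi$ with $\xi$ supported in two blocks, and we select a basis among them. \qed

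\section{Proof of Theorems \ref{t:approx} and \ref{t:main}}\label{s:proof}
We begin with Theorem \ref{t:approx}. The point is that the number of stages depends only on $r$, so that Lemma \ref{l:wall} can absorb all the wall tensors at the end.

\bigskip
{\bf Step 1. Choice of parameters.} Fix $\tau>0$ such that $\bar u$ is strictly short for $g-3\tau\Id$. Let $\zeta$ run through the $n_*$ vectors $e_i$ and $e_i+e_j$, $i<j$. The matrices $\zeta\otimes\zeta$ form a basis of $\Sym_n$, and we call their sum $H_0$. Fix $\delta>0$ with
\begin{equation}\label{e:delta}
4\,(2\delta|H_0|)^{1/2}\leq\tfrac14\sqrt\tau.
\end{equation}
In particular $\delta H_0\leq\tau\Id$. So $\bar u$ is strictly short for the metric $g-\tau\Id-\delta H_0$, and this metric exceeds $\tau\Id$.

By Nash's theorem \cite{Nash54}, a strictly short map of a closed $n$-manifold into $\R^{q_0}$, $q_0\geq2n+1$, is a uniform limit of $C^1$ isometric embeddings. We apply it to the metric just described and mollify. This gives a smooth embedding $\underline u$ with $\|\underline u-\bar u\|_0<\eps/2$, $\nabla\underline u^T\nabla\underline u\geq\tau\Id$ and
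\begin{equation}\label{e:initial}
g-\tau\Id-\nabla\underline u^T\nabla\underline u=\sum_\zeta\rho_\zeta^2\,\zeta\otimes\zeta,\qquad\delta/2\leq\rho_\zeta^2\leq2\delta,
\end{equation}
where the $\rho_\zeta$ are smooth. Admissibility refers to this $\underline u$, which stays fixed from now on.

For a large integer $\Lambda$ set
\begin{gather*}
\sigma=\Lambda^{-(r+1)},\qquad\mu=\sigma^{-20},\qquad K=\sigma\mu,\qquad J=20r(r+1),\\
\lambda_j=\mu\Lambda^j,\qquad E_j=\sigma^{4+j}\qquad(j=0,\dots,J).
\end{gather*}

\bigskip
{\bf Step 2. A first approximation.} Since $k\geq\frac34n_*$ and $n\geq2$, we have $k\geq3$ and $4\lfloor k/2\rfloor\geq\frac43k\geq n_*$. We can therefore divide the vectors $\zeta$ into four groups of at most $\lfloor k/2\rfloor$ elements.

Starting from $\underline u$, for $i=1,\dots,4$ we replace the current map $u$ by $u+\cN_u\phi$. Here $\phi:\T^n\to\R^k$ consists of the spirals \eqref{e:spiral} for the pairs $(\rho_\zeta,\zeta)$ of the $i$-th group, placed in separate coordinate planes, with frequency $\nu=\sigma^{-4i}$. Assume inductively that $u$ is admissible and $\nabla u=O(1;\sigma^4\nu)$. Then $z=\cN_u\phi$ satisfies
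$$
z=O(\nu^{-1};\nu),\quad\nabla z=\cN_u\nabla\phi+O(\sigma^4;\nu),\quad z\cdot\nabla^2u=O(\sigma^4;\nu).
$$
By \eqref{e:perturb} and \eqref{e:spiralmetric}, the induced metric increases by the terms of \eqref{e:initial} from the $i$-th group, up to $O(\sigma^4;\nu)$. Moreover $|\nabla z|\leq(2\delta|H_0|)^{1/2}+C\sigma^4$. By \eqref{e:delta}, the maps remain admissible for large $\Lambda$.

After the four rounds we have a map $\tilde u$ with $\nabla\tilde u=O(1;\sigma^4\mu)$ and
\begin{gather}
\nabla\tilde u^T\nabla\tilde u=g-\tau\Id+O(\sigma^4;\mu),\label{e:tilde-1}\\
\|\tilde u-\underline u\|_0\leq C\sigma^4,\qquad|\nabla\tilde u-\nabla\underline u|\leq\tfrac14\sqrt\tau+C\sigma^4.\label{e:tilde-2}
\end{gather}

\bigskip
{\bf Step 3. Iteration.} For $j=0,\dots,J$ we construct maps $u_j$ with the following properties.
\begin{itemize}
\item[$(1)_j$] $\|u_j-\tilde u\|_1\leq C\sigma$, and $u_j$ is prepared at frequency $\lambda_j$.
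\item[$(2)_j$] There are wall tensors $c_0,\dots,c_{2j}$ of width $d=(r+2)b$ and height $C\sigma^2$ such that
$$
h_j:=g-\tau\Id+\sum_{i=0}^{2j}c_i-\nabla u_j^T\nabla u_j=O(E_j;\lambda_j).
$$
\end{itemize}
By \eqref{e:tilde-2}, the first inequality in $(1)_j$ implies that $u_j$ is admissible once $\Lambda$ is large.

Proposition \ref{p:prepare}, applied to $\tilde u$, together with \eqref{e:tilde-1} gives $u_0$. Given $u_j$, apply Proposition \ref{p:stage} with $h=h_j$, $E=E_j$, $\lambda=\lambda_j$ and $\nu=\lambda_{j+1}$. The conditions \eqref{e:stage-ass} hold, because
$$
(\lambda_j/\lambda_{j+1})^{r+1}=\sigma,\qquad\frac{E_j\lambda_{j+1}^2}{K^2}=\sigma(\sigma\Lambda^2)^{j+1}\leq\sigma.
$$
As $\sigma E_j=E_{j+1}$, the resulting map $u_{j+1}$ satisfies $(1)_{j+1}$ and $(2)_{j+1}$.

\bigskip
{\bf Step 4. Conclusion.} By $(2)_J$ and the choice of $J$,
$$
\|h_J\|_r\leq CE_J\lambda_J^r=C\sigma^4\Lambda^{20r(r+1)-J}=C\sigma^4.
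$$
Also $\|u_J-\underline u\|_0\leq C\sigma$. For nearby points $x,y$ we have $|\underline u(x)-\underline u(y)|\geq\frac34\sqrt\tau|x-y|$, and admissibility then gives $|u_J(x)-u_J(y)|\geq\frac14\sqrt\tau|x-y|$. The other pairs of points are kept apart because $u_J$ is uniformly close to the embedding $\underline u$. So $u_J$ is an embedding for large $\Lambda$.

Now fix $\Lambda$ so large that, in addition, $\|h_J\|_r+\|u_J-\underline u\|_0<\eps/4$ and the common height $\omega$ of the $c_i$ satisfies $4nd\omega<\tau/(2J+1)$. Lemma \ref{l:wall} provides maps $\psi_i:\T^n\to\R^{2n(2d+1)}$, $i=0,\dots,2J$, with
$$
\|\psi_i\|_0+\Bigl\|\nabla\psi_i^T\nabla\psi_i-\Bigl(\frac{\tau}{2J+1}\Id-c_i\Bigr)\Bigr\|_r<\frac{\eps}{4(2J+1)}.
$$
The map $u=(u_J,\psi_0,\dots,\psi_{2J})$ is a smooth embedding. Its induced metric is the sum of the metrics induced by its components. By $(2)_J$ it therefore satisfies $\|u-\bar u\|_0+\|\nabla u^T\nabla u-g\|_r<\eps$. This proves Theorem \ref{t:approx}, with $C(r,b)=2(2d+1)(2J+1)$. \qed

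\begin{proof}[Proof of Theorem \ref{t:main}]
The lower bound and the last statement are Lemma \ref{l:count}. For the upper bound, embed $\cM$ in $\T^{n+1}$ and extend the given metric to a smooth metric on $\T^{n+1}$. Take the subspace from Theorem \ref{t:subspace} in dimension $n+1$. Since $T\geq4$, its dimension is at least $\frac78$ of that of $\Sym_{n+1}$. Apply Theorem \ref{t:approx} with $\bar u=0$ and restrict the resulting embeddings to $\cM$. The dimension of the target is at most
$$
\frac{(n+1)(n+2)}{2}-\frac{(n+1)^2}{T^2}+\bigl(b+2+C(r,b)\bigr)(n+1)\leq n_*-\frac{n^2}{T^2}+C_rn,
$$
where $C_r$ depends only on $r$ because $b$ does.
\end{proof}

\end{document}
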